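\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\tri}{\mathbb T}
\newcommand{\bp}{\bar\phi}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Lozenge dynamics and tilted measures]{Lozenge dynamics, tilted
measures and macroscopic shape: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the single-flip Glauber dynamics for lozenge tilings of a
planar domain of diameter of order $L$. Laslier and Toninelli proved
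that after a time $L^{2+o(1)}$ the rescaled height function is close to
the macroscopic shape, provided that this shape has no frozen region.

We give a short proof of their theorem that uses no determinantal
formula, no sharp fluctuation estimate and no partial differential
equation. The proof applies to every boundary condition, with or without
frozen regions, and shows that any fixed precision is reached in time
$O(L^2(\log L)^3)$.
\end{abstract}

\maketitle

\section{Introduction}

A lozenge tiling of a region of the triangular lattice can be read as a
pile of unit cubes seen from the direction $(1,1,1)$, and is therefore
described by a height function. When the region has diameter of order
$L$ and the tiling is uniformly random, the rescaled height function
converges as $L\to\infty$ to a deterministic macroscopic shape $\bp$
\cite{CKP}. For some boundary conditions $\bp$ is smooth. For others,
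such as the hexagon \cite{CLP}, it has frozen regions, where its slope is
extremal.

The Glauber dynamics adds or removes one cube at a time, each allowed
move having rate one. It is also the zero-temperature dynamics of an
interface in the three-dimensional Ising model. On large scales such an
interface is expected to move by anisotropic mean curvature
\cite{Spohn}, and so to approach $\bp$ in a time of order $L^2$. Laslier
and Toninelli \cite{LT15} confirmed this, up to a factor $L^{o(1)}$, for
shapes without frozen regions, and conjectured it in general. We prove
the general statement.

\begin{maintheorem}[Informal version]
For every boundary condition and every initial condition, at all times
larger than $L^{2+o(1)}$ the rescaled height function is within distance
$o(1)$ of $\bp$ with high probability.
\end{maintheorem}

The precise statement is Theorem \ref{th:main}. Earlier work, and the
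ideas taken from it, are discussed in Section \ref{sec:previous}.

The known proofs trap the interface between deterministic surfaces and
move these surfaces by mesoscopic steps. Each step requires very precise
information on random tilings of small domains. Here the barrier is a
probability measure, and it is moved all at once. Let $V$ be the volume
of the pile and let $\nu_\theta$ be the uniform measure tilted by
$e^{\theta V}$. When $\theta$ is a large multiple of $1/L$, this measure
lives near the highest configuration. Take an increasing function $g$,
and let $I_\theta(g)$ be the sum over all cubes of the mean increase of
$g$ when that cube is added. Running the dynamics from $\nu_\theta$ lowers
the mean of $g$ at rate about $\theta I_\theta(g)$. Decreasing $\theta$
lowers it at rate $|\dot\theta|\Cov_\theta(V,g)$. Hence an
\emph{equilibrium} inequality
\begin{equation}\label{eq:idea}
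\Cov_\theta(V,g)\le T\,I_\theta(g)\qquad\text{for all increasing }g
\end{equation}
keeps the dynamics stochastically below $\nu_{\theta(t)}$, with
$\theta(t)=\theta(0)e^{-t/T}$.

A variant of Wilson's test function \cite{Wilson} gives \eqref{eq:idea},
up to a small error, with $T$ of order $L^2K^2$, where $K$ bounds the
height of the vertical walls of a typical pile. In general $K$ can be of
order $L$. We get around this by flattening the lowest and highest
configurations slightly and using them as floor and ceiling. This moves
the equilibrium by a small fraction of $L$, and it forces $K=O(\log L)$
for every $\theta$.

The proof uses three outside results: the law of large numbers that
defines $\bp$, the FKG inequality, and the discrete Pr\'ekopa--Leindler
inequality.

\section{Lozenge tilings and height functions}

\subsection{Height functions and piles of cubes}\label{sec:height}

We work in lattice units, so our lengths and heights are those of
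\cite{LT15} multiplied by $L$. Let $e_1,e_2$ be the standard basis of
$\Z^2$ and let $e=e_1+e_2$. Joining each site $v$ to $v\pm e_1$,
$v\pm e_2$ and $v\pm e$ turns $\Z^2$ into the triangular lattice.

\begin{definition}\label{def:height}
A \emph{height function} is a map $h:\Z^2\to\Z$ such that
$h(v)-h(v+w)\in\{0,1\}$ for all $v\in\Z^2$ and $w\in\{e_1,e_2,e\}$.
\end{definition}

Up to an additive constant, height functions are the same thing as
lozenge tilings of the plane. Constants are height functions, and so are
the maximum $h\vee h'$ and the minimum $h\wedge h'$ of two height
functions. The difference $h-h'$ changes by at most one along each edge.

The \emph{pile} of $h$ is the set of \emph{cubes}
\[
\{(p,n)\in\Z^2\times\Z:\ n\le h(p-ne)\}.
\]
Definition \ref{def:height} says exactly that this subset of $\Z^3$ is
stable under decreasing any of the three coordinates. If $|h|\le R$, the
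pile is also described by its \emph{column heights}
\begin{equation}\label{eq:z}
z_p=\max\{n:\ n\le h(p-ne)\},\qquad p\in\Z^2 .
\end{equation}
This is an order-preserving bijection between height functions bounded
by $R$ and functions $z:\Z^2\to\Z$ that are bounded by $R$ and
non-increasing in both coordinates. The functions $h$ and $z$ count the
same cubes, along the directions $(1,1,1)$ and $(0,0,1)$ respectively.
Adding a cube raises one value of $h$, and one value of $z$, by one.

\subsection{Uniform measure and macroscopic shape}

The setting is that of \cite{LT15}. Let $U\subset\R^2$ be a compact,
simply connected set bounded by a piecewise smooth simple curve. Let
$\varphi:\R^2\to\R$ be a Lipschitz function whose gradient lies almost
everywhere in the triangle $\tri$ with vertices $(0,0)$, $(-1,0)$,
$(0,-1)$.

\begin{definition}
A \emph{discretization} of $(U,\varphi)$ is a sequence
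$(U_L,\varphi_L)_{L\ge1}$, where $U_L$ is a bounded, simply connected
union of faces of the lattice and $\varphi_L$ is a height function, such
that $L^{-1}\partial U_L$ is at Hausdorff distance $O(1/L)$ from
$\partial U$, and $|\varphi_L(v)-L\varphi(v/L)|=O(1)$ uniformly over the
sites $v\in U_L\cap LU$.
\end{definition}

Let $\Omega^L$ be the set of height functions that agree with
$\varphi_L$ at all sites not in the interior of $U_L$, and let $\pi^L$ be
the uniform measure on $\Omega^L$.

\begin{theorem}[\cite{CKP}]\label{th:CKP}
There is a Lipschitz function $\bp$, depending only on $(U,\varphi)$ and
equal to $\varphi$ outside $U$, such that for every discretization and
every $\epsilon>0$
\[
\pi^L\big(d_L(h)>\epsilon\big)\xrightarrow[L\to\infty]{}0,
\qquad\text{where}\quad
d_L(h)=\max_{v\in U_L\cap\Z^2}\Big|\frac{h(v)}L-\bp\Big(\frac vL\Big)\Big|.
\]
\end{theorem}

The \emph{macroscopic shape} $\bp$ is the minimizer of a surface tension
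functional, but we shall not need this. It is called \emph{non-extremal}
if $\nabla\bp$ exists in the interior of $U$ and is bounded away from
$\partial\tri$.

\section{Dynamics and main result}

The Glauber dynamics is the continuous-time Markov chain on $\Omega^L$ in
which each transition $h\to h\pm\one_v$ that stays in $\Omega^L$ has rate
one. In the tiling, such a transition rotates the three lozenges around
$v$. We write $h^\eta_t$ for the state at time $t$ when the initial state
is $\eta$.

\begin{theorem}\label{th:main}
Let $(U_L,\varphi_L)_{L\ge1}$ be any discretization of any $(U,\varphi)$.
For every $\epsilon>0$ there is $c(\epsilon)<\infty$ such that
\begin{equation}\label{eq:main}
\max_{\eta\in\Omega^L}\ \sup_{t\ge c(\epsilon)L^2(\log L)^3}
\bP\big(d_L(h^\eta_t)>\epsilon\big)\xrightarrow[L\to\infty]{}0 .
\end{equation}
Consequently there is a sequence $\epsilon_L\to0$ such that
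\begin{equation}\label{eq:main2}
\max_{\eta\in\Omega^L}\ \sup_{t\ge L^2(\log L)^4}
\bP\big(d_L(h^\eta_t)\ge\epsilon_L\big)\xrightarrow[L\to\infty]{}0 .
\end{equation}
\end{theorem}

The main theorem of \cite{LT15}, Theorem 3.1 there, is \eqref{eq:main2}
for non-extremal $\bp$, with $L^2(\log L)^4$ replaced by the larger time
$c(\delta)L^{2+\delta}$, for any $\delta>0$. The same statement for
arbitrary $\bp$ is Conjecture 3.1 of that paper. Theorem \ref{th:main}
contains both. Like those statements, it specifies no rate for
$\epsilon_L$ and does not bound the mixing time in total variation.

\subsection{Previous results}\label{sec:previous}

Luby, Randall and Sinclair \cite{LRS} proved polynomial mixing for a
non-local chain that moves whole towers of cubes. Wilson \cite{Wilson}
showed, by means of a weighted volume, that this chain mixes in time
$O(L^2\log L)$. For the single-flip dynamics, Caputo, Martinelli and
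Toninelli \cite{CMT} obtained the mixing time $L^{2+o(1)}$ when $\bp$ is
affine. One of their tools, going back to \cite{CMST}, is that resampling
a column of range $K$ costs a time of order $K^2$ in single flips.

The proof in \cite{LT15} applies this tool in discs of radius about
$\sqrt L$. It matches $\bp$ to second order with the macroscopic shape of
a suitable hexagon, and then uses Petrov's asymptotic analysis of the
hexagon \cite{Petrov}. In \cite{LT23} the result was strengthened to a
mixing time bound, still without frozen regions, using sharp fluctuation
estimates in general smooth domains. Recently Aggarwal and Toninelli
\cite{AT} proved that the mixing time in the hexagon is $L^{2+o(1)}$.
Their multi-scale argument takes \cite{LT15,LT23} as input. We know of no
earlier proof of Theorem \ref{th:main} for general boundary conditions.

Several of our ingredients have precedents. A volume tilt that decreases
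in time is the central idea of \cite{AT}, where the barriers are the
explicit limit shapes of the tilted measures on the hexagon. Perturbing
the boundary data to avoid frozen regions appears in
\cite[Corollary 3.2]{LT15} and in \cite{AT}. Our test function is
Wilson's, with exponential weights of the kind used for biased dynamics
in \cite{GPR,CMTbias}, and our factor $K^2$ is the one of
\cite{CMST,CMT}. Lemma \ref{lem:walls} combines the classical way of
bounding a gradient, by comparison with a translate, with Borell's way of
deducing exponential tails from log-concavity \cite{Borell}. A different
comparison between monotone Glauber dynamics and measures with an
external field is developed in \cite{FY}. What we add is the reduction to
\eqref{eq:idea}, and its proof between a flattened floor and ceiling.

\section{Monotonicity, floors and ceilings}\label{sec:mono}

A \emph{pair} $(h^-,h^+)$ consists of two height functions $h^-\le h^+$,
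the floor and the ceiling, that agree outside a finite set. Given a pair,
let $\Omega$ be the finite set of height functions $h$ with
$h^-\le h\le h^+$, and for $\theta\ge0$ put
\[
V(h)=\sum_v\big(h(v)-h^-(v)\big),\qquad
\nu_\theta(h)=\frac{e^{\theta V(h)}}{\sum_{h'\in\Omega}e^{\theta V(h')}} .
\]
Covariances under $\nu_\theta$ are denoted $\Cov_\theta$. The dynamics of
the pair makes each transition $h\to h\pm\one_v$ within $\Omega$ at rate
one. Let $\mathcal L$ be its generator and $P_t$ its semigroup. Note that
$\Omega^L$, with its dynamics, comes from the pair formed by its minimal
and maximal elements.

We write $\mu\preceq\mu'$ if $\mu(g)\le\mu'(g)$ for all increasing $g$,
where ``increasing'' is always meant in the weak sense. The following
facts are standard.

\begin{lemma}\label{lem:mono}
Let $(h^-,h^+)$ and $(\tilde h^-,\tilde h^+)$ be pairs with
$h^\pm\le\tilde h^\pm$.
\begin{enumerate}
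\item If $h\le h'$ in $\Omega$, then $h'$ is obtained from $h$ by adding
cubes one at a time within $\Omega$.
\item The two dynamics can be coupled so that $h_0\le\tilde h_0$ implies
$h_t\le\tilde h_t$ for all $t$. In particular, $P_t$ preserves increasing
functions.
\item $\nu_\theta\preceq\tilde\nu_\theta$.
\item $\Cov_\theta(f,g)\ge0$ for all increasing $f,g:\Omega\to\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), add a minimal cube among those still missing, and repeat. For
(2), give each site an upward and a downward Poisson clock, shared by the
two chains. Only a move at a site $v$ with $h(v)=\tilde h(v)$ could break
the order. But if $h+\one_v$ is allowed then so is
$\tilde h+\one_v=\tilde h\vee(h+\one_v)$, and if $\tilde h-\one_v$ is
allowed then so is $h-\one_v=h\wedge(\tilde h-\one_v)$. For (3), give the
upward clocks rate $e^\theta$ and let $t\to\infty$; the chains are
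irreducible by (1). Finally, (4) is the FKG inequality \cite{FKG}, which
applies because $\Omega$ is a finite distributive lattice and
$\nu_\theta(h\vee h')\nu_\theta(h\wedge h')=\nu_\theta(h)\nu_\theta(h')$.
\end{proof}

For $g:\Omega\to\R$ define
\[
I_\theta(g)=\sum_{h\nearrow h'}\nu_\theta(h)\big(g(h')-g(h)\big),
\]
where the sum is over all $h,h'\in\Omega$ such that $h'$ is $h$ with one
more cube. This quantity is non-negative when $g$ is increasing. Since
$\nu_\theta(h')=e^\theta\nu_\theta(h)$ in each term, grouping every
transition with its reverse gives the first of the two identities
\begin{equation}\label{eq:identities}
\nu_\theta(\mathcal Lg)=-(e^\theta-1)I_\theta(g),\qquad
\frac{d}{d\theta}\nu_\theta(g)=\Cov_\theta(V,g).
\end{equation}
The second is immediate from the definition of $\nu_\theta$.

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We first reduce the theorem to a comparison between the dynamics and a
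slightly raised equilibrium sample (Claim \ref{claim}). We then prove the
comparison, assuming an equilibrium estimate (Proposition
\ref{prop:cov}).

Fix an integer $A$, independent of $L$, such that with $D=AL$ we have
$U_L\subset[-D,D]^2$ and $|h|\le D$ on $U_L$ for all $h\in\Omega^L$.
Replacing $\varphi_L$ by $(-D)\vee(\varphi_L\wedge D)$ changes neither
the measure nor the dynamics on $U_L$. So we may assume that the minimal
and maximal elements $h^-,h^+$ of $\Omega^L$ satisfy $|h^\pm|\le D$ on
all of $\Z^2$.

\begin{claim}\label{claim}
Fix an integer $m\ge2$ and let $r=\lceil D/m\rceil$. There is $c=c(m,A)$
such that for all $L\ge2$, $\eta\in\Omega^L$ and $t\ge cL^2(\log L)^3$,
and every increasing function $g$ from height functions to $[0,1]$,
\[
\bE\,g(h^\eta_t)\le\pi^L\big(g(h+3r)\big)+c/L .
\]
\end{claim}

\begin{proof}[Proof of Theorem \ref{th:main} given Claim \ref{claim}]
Choose $m$ with $3A/m<\epsilon/2$, so that $3r\le\epsilon L/2$ for large
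$L$. Let $g$ be the indicator of the event that $h(v)/L-\bp(v/L)>\epsilon$
for some site $v\in U_L$. Then
$\pi^L(g(h+3r))\le\pi^L(d_L(h)>\epsilon/2)$, which tends to zero by
Theorem \ref{th:CKP}. This controls upward deviations. The map
$h\mapsto-h(-\,\cdot)$ preserves height functions, reverses their order,
and turns the dynamics into that of the reflected domain. Downward
deviations are therefore controlled as well, and \eqref{eq:main} follows.

For each fixed $j\ge1$, \eqref{eq:main} implies that the left side of
\eqref{eq:main2}, with $1/j$ in place of $\epsilon_L$, tends to zero. It
still does so if $j=j(L)$ tends to infinity slowly enough. Take
$\epsilon_L=1/j(L)$.
\end{proof}

\begin{definition}\label{def:regular}
Let $m,R\ge2$ be integers. A pair $(h^-,h^+)$ is \emph{$(m,R)$-regular}
if
\begin{enumerate}
\item[(i)] $|h^\pm|\le R$ everywhere, and $h^-=h^+$ outside $[-R,R]^2$;
\item[(ii)] $h^\pm(v)-h^\pm(v+me)\le m-1$ for all $v\in\Z^2$.
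\end{enumerate}
\end{definition}

Condition (ii) says that the floor and the ceiling have no vertical wall
of height $m$. The next estimate is proved in Section \ref{sec:cov}.

\begin{proposition}\label{prop:cov}
For all $m\ge2$ and $\lambda>0$ there is $C=C(m,\lambda)$ such that, for
every $(m,R)$-regular pair, every $0<\theta\le\lambda/R$ and every
increasing $g:\Omega\to[0,1]$,
\[
\Cov_\theta(V,g)\le CR^2(\log R)^2\,I_\theta(g)+C .
\]
\end{proposition}

\begin{proof}[Proof of Claim \ref{claim}]
\emph{Step 1: flattening.} Define
\[
\hat h^\pm=\big\lfloor(1-1/m)\,h^\pm\big\rfloor+2r,\qquad R=3D .
\]
An inequality $x-y\le k$ with $k$ an integer implies
$\lfloor x\rfloor-\lfloor y\rfloor\le k$. It follows that $\hat h^\pm$
are height functions and that they satisfy (ii). They agree outside
$[-D,D]^2$ and are bounded by $D+2r\le R$, so they form an
$(m,R)$-regular pair. Since $|h^\pm|/m\le r$,
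\begin{equation}\label{eq:sandwich}
h^\pm+r\le\hat h^\pm\le h^\pm+3r .
\end{equation}
In the rest of this proof $\Omega,V,\nu_\theta,I_\theta,\mathcal L,P_t$
refer to the pair $(\hat h^-,\hat h^+)$. Set
\[
\lambda=(6m)^3,\qquad \theta_0=\lambda/R,\qquad T=CR^2(\log R)^2,
\]
with $C=C(m,\lambda)$ as in Proposition \ref{prop:cov}.

\smallskip
\emph{Step 2: the measure $\nu_{\theta_0}$ lies above every initial
condition.} Suppose that $h\in\Omega$ does not satisfy $h\ge h^+$. By
\eqref{eq:sandwich}, $\hat h^+(v)-h(v)\ge r$ at some site $v$. Then
$\hat h^+-h\ge r/2$ at all sites $v+(i,j)$ with $0\le i,j\le r/2$, since
these are within graph distance $r/2$ of $v$. Hence
\[
V(\hat h^+)-V(h)\ge r^3/8\ge R^3/\lambda,\qquad\text{and so}\qquad
\nu_{\theta_0}(h)\le e^{-R^2}.
\]
The square $[-D,D]^2$ has at most $R^2$ sites, and the height at each
site takes at most two values given the height at its left neighbour.
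Thus $|\Omega|\le2^{R^2}$, and $h\ge h^+\ge\eta$ except on an event of
$\nu_{\theta_0}$-probability at most $(2/e)^{R^2}$. (Here, and in
exponentials, $e$ is Euler's number.) Since $h^\pm\le\hat h^\pm$, Lemma
\ref{lem:mono}(2) gives
\begin{equation}\label{eq:step2}
\bE\,g(h^\eta_t)\le\nu_{\theta_0}(P_tg)+(2/e)^{R^2}.
\end{equation}

\smallskip
\emph{Step 3: lowering the tilt.} For $0\le s\le t$ let
$\theta=\theta(s)=\theta_0e^{-s/T}$ and $g_s=P_{t-s}g$. The function
$g_s$ is increasing and takes values in $[0,1]$. By
\eqref{eq:identities}, Proposition \ref{prop:cov} and
$e^\theta-1\ge\theta$,
\[
\frac{d}{ds}\nu_{\theta(s)}(g_s)
=-\frac\theta T\Cov_\theta(V,g_s)+(e^\theta-1)I_\theta(g_s)
\ge-\frac{C\theta}T=C\,\theta'(s).
\]
Integrating from $0$ to $t$, we obtain
\begin{equation}\label{eq:step3}
\nu_{\theta_0}(P_tg)\le\nu_{\theta(t)}(g)+C\lambda/R .
\end{equation}

\smallskip
\emph{Step 4: back to the uniform measure.} If $t\ge3T\log R$ then
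$\theta(t)\le\lambda R^{-4}$. As $0\le V\le2R^3$, the second identity in
\eqref{eq:identities} gives $\nu_{\theta(t)}(g)\le\nu_0(g)+2\lambda/R$.
Finally, \eqref{eq:sandwich} and Lemma \ref{lem:mono}(3), applied with
the higher pair $(h^-+3r,h^++3r)$, give $\nu_0(g)\le\pi^L(g(h+3r))$.
Together with \eqref{eq:step2} and \eqref{eq:step3}, and since $R=3AL$,
this proves the claim.
\end{proof}

\section{Proof of Proposition \ref{prop:cov}}\label{sec:cov}

Write $q=e^\theta$, so that $1<q^R\le e^\lambda$. We describe
configurations by their column heights \eqref{eq:z}. Let $z^\pm$
correspond to $h^\pm$, and let $\Lambda=\{p:z^-_p<z^+_p\}$ be the set of
columns that can move. A cube $(p,n)$ between floor and ceiling has
$|n|\le R$ and $p-ne\in[-R,R]^2$. So $\Lambda\subset[-2R,2R]^2$, and for
$p\in\Lambda$ and $z\in\Omega$,
\begin{equation}\label{eq:sizes}
|\Lambda|\le25R^2,\qquad|p_1-p_2|\le2R,\qquad
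\Big|z_p-\frac{p_1+p_2}2\Big|\le3R .
\end{equation}

Under $\nu_\theta$, given all the other columns, $z_p$ ranges over the
integers between
\[
a_p=\max(z_{p+e_1},z_{p+e_2},z^-_p)\quad\text{and}\quad
b_p=\min(z_{p-e_1},z_{p-e_2},z^+_p),
\]
with probabilities proportional to $q^{z_p}$. Let $E_p$ and $\Cov_p$ be
the expectation and covariance for this conditional law, and let
$\ell_p=b_p-a_p\le2R$. Condition (ii) of Definition \ref{def:regular} is
used only in the following lemma, which we prove at the end of the
section.

\begin{lemma}\label{lem:walls}
If $p\in\Lambda$ and $j\ge1$ is a power of two, then
$\nu_\theta(\ell_p\ge2mj)\le2^{-j}$.
\end{lemma}

\subsection{The test function}

Put $W(k)=(2R+1)^2-k^2$. For $|k|\le2R+1$ we have $0\le W(k)\le9R^2$, and
\begin{equation}\label{eq:W}
W(k)-\tfrac12W(k-1)-\tfrac12W(k+1)=1 .
\end{equation}
Define
\[
w_p=W(p_1-p_2)\,q^{-(p_1+p_2)/2},\qquad
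\Phi=\sum_{p\in\Lambda}\frac{w_p\,q^{z_p}}{q-1},\qquad
\Psi=\sum_{p\in\Lambda}(\Phi-E_p\Phi).
\]
Summing two geometric series gives
\[
E_p\,q^{z_p}=\frac{\sum_{n=a_p}^{b_p}q^{2n}}{\sum_{n=a_p}^{b_p}q^{n}}
=\frac{q^{a_p}+q^{b_p+1}}{1+q},
\]
and therefore
\begin{equation}\label{eq:Psi}
\Psi=\sum_{p\in\Lambda}\frac{w_p}{q-1}
\Big(q^{z_p}-\frac{q^{a_p}+q^{b_p+1}}{1+q}\Big).
\end{equation}

\begin{lemma}\label{lem:test}
Adding a cube increases $\Phi$ by an amount between $0$ and
$9e^{3\lambda}R^2$, and increases $\Psi$ by at least $e^{-3\lambda}$.
\end{lemma}

\begin{proof}
Suppose that $z_p$ goes from $n$ to $n+1$. Put $k=p_1-p_2$ and
$u=q^{n-(p_1+p_2)/2}$. By \eqref{eq:sizes},
$e^{-3\lambda}\le u\le e^{3\lambda}$. Both $\Phi$ and the term of index
$p$ in \eqref{eq:Psi} increase by $w_pq^n=uW(k)$. This proves the first
assertion.

The only other quantities in \eqref{eq:Psi} that depend on $z_p$ are
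$a_{p-e_1}$, $b_{p+e_2}$, $a_{p-e_2}$ and $b_{p+e_1}$. Each of them is
either unchanged or goes from $n$ to $n+1$. Now $a_{p-e_1}$ can change
only if $z_{p-e_1+e_2}\le n$, while $b_{p+e_2}$ can change only if
$z_{p-e_1+e_2}\ge n+1$. So at most one of these two changes. The
resulting decrease of $\Psi$ is zero if the column concerned is not in
$\Lambda$. Otherwise it is the same in both cases:
\[
\frac{w_{p-e_1}\,q^n}{1+q}=\frac{w_{p+e_2}\,q^{n+1}}{1+q}
=\frac{\sqrt q}{1+q}\,uW(k-1)\le\frac12\,uW(k-1).
\]
In the same way, $a_{p-e_2}$ and $b_{p+e_1}$ together decrease $\Psi$ by
at most $\frac12uW(k+1)$. By \eqref{eq:W}, $\Psi$ increases by at least
$u$.
\end{proof}

\subsection{The covariance bound}

By Lemmas \ref{lem:test} and \ref{lem:mono}(1), the function
$e^{3\lambda}\Psi-V$ is increasing. The FKG inequality and the definition
of $\Psi$ then give
\begin{equation}\label{eq:FKG}
\Cov_\theta(V,g)\le e^{3\lambda}\Cov_\theta(\Psi,g)
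=e^{3\lambda}\sum_{p\in\Lambda}\nu_\theta\big(\Cov_p(\Phi,g)\big).
\end{equation}

Let $\nabla_pg(z)=g(z+\one_p)-g(z)$ if $z_p<b_p$, and $\nabla_pg(z)=0$
otherwise. Then $\nabla_pg\ge0$ and
$I_\theta(g)=\sum_{p\in\Lambda}\nu_\theta(\nabla_pg)$. Fix all columns
except $p$. As $z_p$ runs from $a_p$ to $b_p$, the oscillation of $\Phi$
is at most $9e^{3\lambda}R^2\ell_p$. The oscillation of $g$ is at most
$1$, and it equals the sum of $\nabla_pg$ over the values of $z_p$. Each
of these values has conditional probability at least
$q^{-\ell_p}/(\ell_p+1)\ge e^{-2\lambda}/(\ell_p+1)$. So the oscillation
of $g$ is also at most $e^{2\lambda}(\ell_p+1)E_p\nabla_pg$. A covariance
is at most the product of the two oscillations. Hence, for any integer
$K\ge1$,
\begin{equation}\label{eq:column}
\Cov_p(\Phi,g)\le9e^{5\lambda}R^2
\Big(K^2\,E_p\nabla_pg+2R\,\one_{\{\ell_p\ge K\}}\Big).
\end{equation}

Take $K=2mj$, where $j$ is a power of two between $5\log_2R$ and
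$10\log_2R$. Lemma \ref{lem:walls} gives
$\nu_\theta(\ell_p\ge K)\le R^{-5}$. Inserting \eqref{eq:column} in
\eqref{eq:FKG} and using $|\Lambda|\le25R^2$, we find
\[
\Cov_\theta(V,g)\le9e^{8\lambda}\big(R^2K^2I_\theta(g)+50\big).
\]
Since $K\le20m\log_2R$, this proves Proposition \ref{prop:cov}.\qed

\subsection{Vertical walls are short}

We use the discrete Pr\'ekopa--Leindler inequality. It is due to Klartag
and Lehec \cite{KL} in dimension one, and to Halikias, Klartag and Slomka
in the following form. Integer parts are taken coordinate by coordinate.

\begin{theorem}[{\cite[Theorem 1.2]{HKS}}]\label{th:PL}
If $f_1,f_2,f_3,f_4:\Z^d\to[0,\infty)$ satisfy
\[
f_1(x)f_2(y)\le f_3\Big(\Big\lfloor\frac{x+y}2\Big\rfloor\Big)\,
f_4\Big(\Big\lceil\frac{x+y}2\Big\rceil\Big)
\qquad\text{for all }x,y\in\Z^d,
\]
then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:walls}]
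Let $s=p-e_1$, so that $s+e=p+e_2$, and let $G(z)=z_s-z_{s+e}$. Then
$0\le\ell_p\le G$, and it is enough to bound the tail of $G$.

We first bound its mean. Consider the translation
\[
\tau h=h(\cdot+me)+m-1,\qquad\text{that is, by \eqref{eq:z},}\qquad
(\tau z)_s=z_{s+e}+m-1 .
\]
It maps $\nu_\theta$ to the tilted measure of the pair
$(\tau h^-,\tau h^+)$. Condition (ii) says precisely that
$h^\pm\le\tau h^\pm$. By Lemma \ref{lem:mono}(3),
$\nu_\theta(z_s)\le\nu_\theta(z_{s+e})+m-1$. Thus $\nu_\theta(G)\le m$,
and Markov's inequality gives
\begin{equation}\label{eq:half}
\nu_\theta(G\ge2m)\le1/2 .
\end{equation}

Next, let $k\ge1$ be an integer and let $z,z'\in\Omega$ with
$G(z)\ge2k$. The two rounded midpoints $\lfloor(z+z')/2\rfloor$ and
$\lceil(z+z')/2\rceil$ are non-increasing in both coordinates and lie
between $z^-$ and $z^+$, so they belong to $\Omega$. Their sum is $z+z'$,
so the product of their $\nu_\theta$-probabilities is
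$\nu_\theta(z)\nu_\theta(z')$. Both satisfy $G\ge k$, because
$G(z')\ge0$ and $k$ is an integer. View $\nu_\theta$ as a function on
$\Z^\Lambda$ that vanishes outside $\Omega$, and apply Theorem
\ref{th:PL} with $f_1=\nu_\theta\one_{\{G\ge2k\}}$, $f_2=\nu_\theta$ and
$f_3=f_4=\nu_\theta\one_{\{G\ge k\}}$. This yields
\[
\nu_\theta(G\ge2k)\le\nu_\theta(G\ge k)^2 .
\]
Starting from \eqref{eq:half} and iterating, we get
$\nu_\theta(G\ge2mj)\le2^{-j}$ for $j=1,2,4,\dots$
\end{proof}

\end{document}
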